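\documentclass[10pt]{amsart}

\usepackage{amsmath, amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}

\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\depth}{depth}
\newcommand{\PSPACE}{\mathsf{PSPACE}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{step}{Step}

\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{Small Cancellation Subgroups of Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hume and Sisto asked which infinitely presented small cancellation groups are subgroups of hyperbolic groups. We answer this question up to padding, that is, up to inserting new generators into the relators. A presentation can be padded to a $C'(1/6)$ presentation of a subgroup of a hyperbolic group if and only if its relators are recursively enumerable. The padding can be chosen of quasi-polynomial length if and only if the relators can be listed in polylogarithmic space. As an application, we obtain a hyperbolic group with a finitely generated subgroup that is lacunary hyperbolic but not hyperbolic, and hence has non-homeomorphic asymptotic cones. The embeddings are obtained by running an alternating Turing machine in a $2$-complex that immerses into a finite small cancellation complex.
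\end{abstract}

\maketitle

\section{Introduction}

In dimension two, the finitely presented subgroups of a hyperbolic group are controlled by the following theorem. It applies, for instance, to every torsion-free group with a finite $C'(1/6)$ presentation.

\begin{theorem}[Gersten]\cite[Theorem 5.4]{Ge96}
In a hyperbolic group of cohomological dimension at most $2$, every subgroup of type $FP_2$ is hyperbolic.
\end{theorem}

Rips showed that such groups can have finitely generated subgroups that are not finitely presented~\cite{Ri82}, and much less is known about which groups arise in this way. Groups with an infinite small cancellation presentation are natural candidates, since they are direct limits of hyperbolic groups. Kapovich and Wise found hyperbolic groups with infinitely presented $C(6)$ subgroups~\cite{KaWi01}. On the other hand, Hume and Sisto found a $C'(1/6)$ group that does not even embed coarsely into a hyperbolic group~\cite{HuSi17}. The second part of their Question~1.5 is the following.

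\begin{question}[Hume--Sisto]\label{qu:HS}
Which infinitely presented small cancellation groups are subgroups of some hyperbolic group?
\end{question}

We answer Question~\ref{qu:HS} up to the operation of padding defined below. A \emph{relator} is a non-empty cyclically reduced word, regarded up to cyclic permutation and inversion. In a presentation $\langle S\mid R\rangle$ the set $S$ is always finite, $R$ is a set of relators, and $R^*$ denotes the set of all words representing them. Logarithms are in base $2$.

\begin{definition}[Padding]
A \emph{padding} of $\langle S\mid R\rangle$ is a presentation $\langle S\sqcup T\mid \hat R\rangle$ with a bijection $r\mapsto \hat r$ from $R$ to $\hat R$, such that deleting the letters of $T^{\pm1}$ from $\hat r$ leaves exactly $r$. The padding is \emph{embeddable} if it satisfies $C'(1/6)$ and presents a subgroup of a hyperbolic group.
\end{definition}

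We say that $R$ \emph{can be listed in space $f(n)$} if there is a deterministic Turing machine which, given $n$ in binary, uses work space $O(f(n))$ and halts after printing a list of words that represent exactly the relators of length $n$ in $R$. The output tape is write-only and repetitions are allowed.

\begin{theorem}\label{thm:main}
Let $\langle S\mid R\rangle$ be a presentation.
\begin{enumerate}
\item It has an embeddable padding if and only if $R^*$ is recursively enumerable.
\item It has an embeddable padding with $|\hat r|\leq 2^{p(\log |r|)}$ for some polynomial $p$ if and only if $R$ can be listed in space polynomial in $\log n$.
\item It has an embeddable padding with $|\hat r|\leq 2^{p(|r|)}$ for some polynomial $p$ if and only if $R^*$ belongs to $\PSPACE$.
\end{enumerate}
In each case the padding can be chosen to use four new generators, to satisfy $C'(1/12)$, and to present a subgroup of a torsion-free group with a finite $C'(1/12)$ presentation.
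\end{theorem}

The first statement is a counterpart for hyperbolic groups of Higman's embedding theorem~\cite{Hi61}. The other two correspond to its refinements by Birget, Olshanskii, Rips and Sapir~\cite{BORS02} and by Olshanskii~\cite{Ol12}. In contrast with those results, the group has to be modified, see Remark~\ref{rem:needed}. In particular, we do not obtain a criterion for a given unpadded presentation to define a subgroup of a hyperbolic group. For such presentations we prove a necessary condition, Theorem~\ref{thm:restrictions}, and the second statement above shows that it becomes sufficient after a padding of quasi-polynomial length.

\subsection{An application to asymptotic cones}

A finitely generated group is hyperbolic if and only if all its asymptotic cones are $\mathbb R$-trees~\cite{Gr93}. It is \emph{lacunary hyperbolic} if at least one of them is~\cite{OOS09}. The two notions agree for finitely presented groups by a theorem of M.~Kapovich and Kleiner~\cite[Appendix]{OOS09}, and they differ in general by an example of Thomas and Velickovic~\cite{ThVe00}. It turns out that they already differ for subgroups of hyperbolic groups.

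\begin{corollary}\label{cor:lacunary}
There is a torsion-free hyperbolic group of cohomological dimension $2$ with a finitely generated subgroup $H$ that is lacunary hyperbolic and not hyperbolic. In particular, $H$ has two non-homeomorphic asymptotic cones.
\end{corollary}

\begin{proof}
Let $n_0=1$ and $n_{i+1}=2^{n_i}$. The relators of $\langle \sigma\mid \sigma^{n_i},\ i\geq0\rangle$ can be listed in space $\log n$. Let $H$ be the group defined by the padding given by Theorem~\ref{thm:main}(2). It is a subgroup of a torsion-free finitely presented $C'(1/12)$ group.

The $i$-th relator of $H$ has length between $n_i$ and $2^{p(\log n_i)}$, and $n_{i+1}/2^{p(\log n_i)}\to\infty$. Thus the set of relator lengths misses intervals $[\alpha,\beta]$ with $\beta/\alpha$ arbitrarily large. For a $C'(1/12)$ presentation this is equivalent to lacunary hyperbolicity~\cite[Proposition 3.12]{OOS09}. By Lemma~\ref{lem:greendlinger} no relator follows from the others, so $H$ is not finitely presented and hence not hyperbolic. Therefore some cone of $H$ is not an $\mathbb R$-tree. Being geodesic, that cone contains a simple closed curve, so it is not homeomorphic to an $\mathbb R$-tree.
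\end{proof}

\subsection{Restrictions on the relators}

One direction of Theorem~\ref{thm:main} comes from the following result, in which no padding is involved. Its first assertion should be compared with the obstruction to coarse embeddings in~\cite[Proposition 3.5]{HuSi17}.

\begin{theorem}\label{thm:restrictions}
Let $\langle S\mid R\rangle$ be a $C'(1/6)$ presentation of a subgroup of a hyperbolic group. Then the number of relators of length at most $n$ is bounded by a polynomial in $n$, and $R$ can be listed in space $(\log n)^3$.
\end{theorem}

Together, the two theorems describe the scales at which relators can occur. Call two sets of positive integers \emph{close} if there is a polynomial $p$ such that for each $m$ in one of the sets there is $n$ in the other with $\log m\leq p(\log n)$ and $\log n\leq p(\log m)$. This is an equivalence relation.

\begin{corollary}
A set of positive integers is close to the set of relator lengths of a $C'(1/6)$ presentation of a subgroup of a hyperbolic group if and only if it is close to a set whose binary expansions form a language in $\PSPACE$.
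\end{corollary}

\begin{proof}
Such a set of relator lengths is in $\PSPACE$ by Theorem~\ref{thm:restrictions}. Conversely, if $\Lambda$ is in $\PSPACE$, apply Theorem~\ref{thm:main}(2) to $\langle\sigma\mid\sigma^n,\ n\in\Lambda\rangle$.
\end{proof}

\begin{remark}\label{rem:needed}
The converse of Theorem~\ref{thm:restrictions} is false without padding. Consider the presentation $\langle g,h\mid (g^nh^n)^7,\ n\geq1\rangle$, of the kind used in~\cite{ThVe00}. It satisfies $C'(1/6)$ and its relators can be listed in space $\log n$. If the group were contained in a hyperbolic group, then $\langle g^n,h^n\rangle$ would be free for some $n\geq 1$ by~\cite[Proposition III.$\Gamma$.3.20]{BrHa99}. This would force $g^nh^n=1$, contrary to Lemma~\ref{lem:greendlinger}.
\end{remark}

\subsection{The proof of Theorem~\ref{thm:main}}

The other direction of Theorem~\ref{thm:main} rests on the following construction. A function computed in polynomial space is allowed to have values of exponential length.

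\begin{theorem}\label{thm:construction}
Let $S$ be a finite set, let $L$ be a language in $\PSPACE$, and let $v\mapsto r(v)$ be a function from $L$ to the reduced words over $S^{\pm1}$ that is computable in polynomial space. Then there are a polynomial $q$, an integer $\mu\geq 2$, and cyclically reduced words $\rho_v$, $v\in L$, in the generators $S\sqcup\{a,b,s,t\}$ such that:
\begin{enumerate}
\item deleting the letters $a^{\pm1},b^{\pm1},s^{\pm1},t^{\pm1}$ from $\rho_v$ leaves $r(v)$;
\item $\mu^{q(|v|)}\leq|\rho_v|\leq2\mu^{q(|v|)}$;
\item the words $\rho_v$ represent pairwise distinct relators and satisfy $C'(1/12)$;
\item the group $\langle S,a,b,s,t\mid\rho_v,\ v\in L\rangle$ embeds in a torsion-free group with a finite $C'(1/12)$ presentation.
\end{enumerate}
\end{theorem}

The ambient group is a variant of the Rips construction~\cite{Ri82}. As in~\cite{KaWi01}, conjugation relations are imposed in one direction only, so that long relators arise by iterating substitutions. The new point is that a computation decides which iterates become relators. A related use of free subgroups, to encode a connectivity problem in right-angled Artin groups, appears in recent work of Kazachkov~\cite{Ka26}.

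\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that there is an embeddable padding. By Theorem~\ref{thm:restrictions} we can enumerate $\hat R$, and deleting the new letters enumerates $R$. Conversely, fix a machine that enumerates $R^*$. Let $L$ be the set of words $0^N$ such that, at step $N$, the machine finishes printing a word whose relator has not appeared before, and let $r(0^N)$ be that word. Both $L$ and $r$ are computable in polynomial time, so Theorem~\ref{thm:construction} provides the padding. This proves (1).

Note that $R^*$ is in $\PSPACE$ if and only if $R$ can be listed in space polynomial in $n$. We can therefore prove (2) and (3) together, with $f(n)=\lceil\log(n+1)\rceil$ and $f(n)=n$ respectively.

Suppose that there is an embeddable padding with $|\hat r|\leq2^{p(f(|r|))}$. Given $n$, run the algorithm of Theorem~\ref{thm:restrictions} for $\hat R$ on each length up to $2^{p(f(n))}$. For each word that it produces, count the letters from $S^{\pm1}$. If there are exactly $n$, recompute the word and print those letters. This lists $R$ in space polynomial in $f(n)$.

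Conversely, suppose that $R$ can be listed in space polynomial in $f(n)$. Let $L$ consist of the words
\[ v=\mathrm{bin}(n)\,\#\,\mathrm{bin}(j)\,\#\,0^{f(n)} \]
such that the list for $n$ has a $j$-th entry, and no earlier entry represents the same relator. Let $r(v)$ be that entry. Entries can be compared letter by letter by rerunning the machine, and $f(n)\leq|v|$, so $L$ and $r$ are computable in polynomial space. Since the machine halts, $\log j$ is bounded by a polynomial in $f(n)$, and hence so is $|v|$. Theorem~\ref{thm:construction} now gives a padding of the required length.
\end{proof}

\subsection{Outline}
Section~\ref{sec:prelim} collects facts on small cancellation and on space-bounded computation. Section~\ref{sec:machines} describes the machines that we simulate. Theorem~\ref{thm:construction} is proved in Section~\ref{sec:construction}, and Theorem~\ref{thm:restrictions} in Section~\ref{sec:restrictions}.

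\section{Preliminaries}\label{sec:prelim}

\subsection{Small cancellation}

A \emph{piece} of $\langle S\mid R\rangle$ is a common prefix of two distinct words of $R^*$. The presentation satisfies $C'(\varepsilon)$ if each piece that is a prefix of $r\in R^*$ has length less than $\varepsilon|r|$. A group with a finite $C'(1/6)$ presentation is hyperbolic. If no relator is a proper power, then it is torsion-free of cohomological dimension at most $2$.

\begin{lemma}[Greendlinger]\cite[Ch.~V, Theorem 4.4]{LySc01}\label{lem:greendlinger}
Let $H=\langle S\mid R\rangle$ satisfy $C'(1/6)$. Every non-empty reduced word that is trivial in $H$ contains a prefix $u$ of some $r\in R^*$ with $|u|>|r|/2$.
\end{lemma}

\begin{lemma}\cite[Lemma 2.15]{GrSi18}\label{lem:convex}
Let $H=\langle S\mid R\rangle$ satisfy $C'(1/6)$. Each relator labels an isometrically embedded convex cycle in the Cayley graph. In particular, a subword $u$ of $r\in R^*$ is geodesic if $|u|\leq|r|/2$, and it is the only geodesic word representing its element if $|u|<|r|/2$.
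\end{lemma}

\begin{lemma}\label{lem:recognize}
Let $H=\langle S\mid R\rangle$ satisfy $C'(1/6)$. A non-empty cyclically reduced word $w$ belongs to $R^*$ if and only if it is trivial in $H$ and all its cyclic subwords of length at most $|w|/2$ are geodesic.
\end{lemma}

\begin{proof}
The conditions are necessary by Lemma~\ref{lem:convex}. Assume that they hold. By Lemma~\ref{lem:greendlinger} there are a cyclic permutation $uw'$ of $w$ and a word $ur'\in R^*$ with $|r'|<|u|$. The word $u$ is not geodesic, so $|u|>|w|/2$, and therefore $w'$ is geodesic. Since $w'=r'$ in $H$, Lemma~\ref{lem:convex} shows that $w'$ and $r'$ are the same word.
\end{proof}

\subsection{Labelled complexes}

A directed graph with edges labelled by a set $X$ is \emph{folded} if each vertex has at most one outgoing and at most one incoming edge with each label. In a folded graph, two paths with the same label coincide as soon as they are at the same vertex at the same time. The next lemma is a standard form of Dehn's algorithm; compare the injectivity criteria of McCammond and Wise~\cite{McWi05}.

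\begin{lemma}\label{lem:inject}
Let $G=\langle X\mid Q\rangle$ satisfy $C'(1/6)$. Let $Y$ be a connected $2$-complex whose $1$-skeleton is a folded $X$-labelled graph and whose $2$-cells have boundary labels in $Q^*$. Suppose that whenever a path in $Y$ is labelled by a prefix $u$ of some $r\in Q^*$ with $|u|>|r|/2$, it extends to a boundary path of a $2$-cell with label $r$. Then reading labels defines an injective homomorphism $\pi_1Y\to G$.
\end{lemma}

\begin{proof}
Suppose not, and take a shortest based loop that is essential in $Y$ and has trivial label in $G$. Since the graph is folded, the label is reduced. By Lemma~\ref{lem:greendlinger} and the hypothesis, the loop runs along more than half of the boundary of a $2$-cell. Pushing it across that cell gives a shorter homotopic loop, a contradiction.
\end{proof}

\subsection{Space-bounded computation}

A halting machine that uses space $m$, at least logarithmic in the length of its input, runs for $2^{O(m)}$ steps. Space-bounded algorithms are composed in the usual way: an intermediate word is never stored, and its letters are recomputed when they are needed. We also use the following theorem.

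\begin{theorem}[Chandra--Kozen--Stockmeyer]\cite{CKS81}\label{thm:CKS}
Every language in $\PSPACE$ is decided by an alternating Turing machine all of whose branches halt in polynomial time.
\end{theorem}

\section{Stack machines}\label{sec:machines}

Let $A=A_1\sqcup\dots\sqcup A_k$ be a finite alphabet, and write $\ind x=i$ for $x\in A_i$. A \emph{configuration} is an element $v$ of $V=A_1^*\times\dots\times A_k^*$, and its coordinates are its \emph{stacks}. Let $|v|$ be the total length of the stacks, and let $o$ be the configuration with $|o|=0$. For $x\in A_i$, let $vx$ be obtained from $v$ by appending $x$ to the $i$-th stack. The \emph{configuration graph} has vertex set $V$ and an edge labelled $x$ from $v$ to $vx$ for all $v\in V$ and $x\in A$. It is folded.

The \emph{type} of a configuration records, for each stack, its last letter or the fact that it is empty. If $v$ has type $\tau$, then the type of $vx$ depends only on $\tau$ and $x$, and is denoted by $\tau x$. Let $\ind v=\ind\tau$ be the largest index of a non-empty stack, with $\ind o=0$. Configurations with $\ind v\leq1$ are called \emph{inputs} and are identified with words over $A_1$.

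A \emph{move} is a reduced word $m$ over $A^{\pm1}$ such that, for each $i$, the letters of $m$ from $A_i^{\pm1}$ spell the empty word or a word of the form $x^{-1}$, $x'$ or $x^{-1}x'$ with $x,x'\in A_i$. There are finitely many moves, and the inverse of a move is a move. A move $m$ is \emph{applicable} at $v$ if it labels a path starting at $v$, and then $vm$ denotes the end of that path. Applicability depends only on the type of $v$. Every vertex $v'$ of the path satisfies $|v'|\leq|v|+k$.

\begin{definition}[Stack machine]
A \emph{stack machine} with output alphabet $S$ declares each type to be terminal or non-terminal. To a terminal type it assigns a bit. To a non-terminal type it assigns two applicable moves $m_0,m_1$ and, for each pair of bits $(\beta_0,\beta_1)$, a bit $\beta$ and an expression $E(Y_0,Y_1)$. The expression is the empty word, a letter of $S^{\pm1}$, or one of $Y_0$, $Y_1$, $Y_0Y_1$.

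The \emph{value} of a configuration $v$ is a pair consisting of a bit and an output word, defined inductively. If $v$ has terminal type, its value is the assigned bit with the empty word, and $\depth v=0$. If $v$ has non-terminal type and $vm_0,vm_1$ have values $(\beta_0,w_0),(\beta_1,w_1)$, then $v$ has value $(\beta,E(w_0,w_1))$, where $\beta$ and $E$ are assigned to $(\beta_0,\beta_1)$, and $\depth v=1+\max_i\depth(vm_i)$. Configurations not reached by this induction have no value.
\end{definition}

\begin{lemma}\label{lem:machine}
Let $L$ and $r$ be as in Theorem~\ref{thm:construction}, and let $\$$ be a new letter. There are a stack machine and integers $d,C\geq1$ with the following property. Write $\bar v=v\,\$^{(|v|+2)^d}$. An input has a value with bit $1$ if and only if it equals $\bar v$ for some $v\in L$. In that case its output word is $r(v)$ and its depth is at most $C|\bar v|$.
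\end{lemma}

\begin{proof}
Choose $d_0$ so that $|r(v)|\leq2^{e(v)}$ for all $v\in L$, where $e(v)=(|v|+2)^{d_0}$. Number the positions in $r(v)$ by bit strings of length $e(v)$ in lexicographic order. For $\sigma\in S^{\pm1}$, let $L_\sigma$ be the set of pairs $(v,i)$ such that $v\in L$ and $r(v)$ has the letter $\sigma$ in position $i$. These languages are in $\PSPACE$. By Theorem~\ref{thm:CKS}, for some $d\geq d_0$ the languages $L$ and $L_\sigma$ are decided, on the inputs $v$ and $(v,i)$, by alternating machines with binary branching that halt within $(|v|+2)^d$ steps on every branch.

A stack machine simulates a step of a multitape Turing machine by a bounded number of moves. Each tape is stored as two stacks. The state is the only letter on the last stack, which is empty in the initial state. A deterministic step has $m_0=m_1$ and passes the value on unchanged. At universal and existential steps the bits are combined by conjunction and disjunction.

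Our machine first moves its input to a tape and checks that it has the form $\bar v$ for a word $v$ over the alphabet of $L$. If not, it returns the bit $0$. On an input of this form the check takes $O(|\bar v|)$ steps, since polynomials are time-constructible. The machine then branches, and returns the bit of the first branch with the output word of the second.

The first branch decides whether $v\in L$. The second branches $e(v)$ times, writing down a bit string $i$ and using the expression $Y_0Y_1$ each time. It then goes through the letters $\sigma\in S^{\pm1}$. For each of them it branches into a test of $(v,i)\in L_\sigma$ and the treatment of the remaining letters. It returns $\sigma$ if the test has bit $1$, and the output word of the other branch otherwise. When no letters remain, it returns the empty word. For $v\in L$ the resulting output word is $r(v)$, and every branch has length $O(|\bar v|)$.
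\end{proof}

\section{Proof of Theorem~\ref{thm:construction}}\label{sec:construction}

Fix the machine of Lemma~\ref{lem:machine}, with $A$ disjoint from $S$. Put $q(n)=n+(n+2)^d$ and $\bar L=\{\bar v\colon v\in L\}$. Then $|\bar v|=q(|v|)\geq1$, and no word of $\bar L$ is a prefix of another.

\subsection{A labelled graph and a finite presentation}

Let $\Gamma$ be obtained from the configuration graph by adding, at each vertex $v$, one loop with each of the following labels:
\begin{itemize}
\item $a_\tau$ and $b_\tau$, where $\tau$ is the type of $v$, and each $\sigma\in S$;
\item $s$ and $t$, if $v$ is an input;
\item $c_\beta$ and $y$, if $v$ has a value with bit $\beta$;
\item $c_{m,\beta}$ and $y_m$, for each move $m$ applicable at $v$ such that $vm$ has a value with bit $\beta$.
\end{itemize}
Let $X$ be the finite set consisting of $A$, $S$, and the symbols $a_\tau,b_\tau,s,t,c_\beta,y,c_{m,\beta},y_m$ for all types, moves and bits. Then $\Gamma$ is a folded $X$-labelled graph in which letters outside $A$ label only loops. We write $a,b$ for $a_\tau,b_\tau$ when $\tau$ is the type of $o$.

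We define a group $G$ with generating set $X$ and relations of the form $u=W$. The word $u$ is the \emph{head} of the relation. For each type $\tau$ there is one relation for each of the heads below. It comes with an auxiliary word $p$, which is empty unless specified.
\begin{enumerate}[label=(R\arabic*)]
\item $u=xa_{\tau x}x^{-1}$, $u=xb_{\tau x}x^{-1}$ and $u=x\sigma x^{-1}\sigma^{-1}$, for $\sigma\in S$ and $x\in A$ with $\ind x\geq\ind\tau$.
\item $u=xx'x^{-1}x'^{-1}$, for $x,x'\in A$ with $\ind x\geq\ind\tau$ and $\ind x'<\ind x$.
\item $u=c_\beta$ and $u=y$, if $\tau$ is terminal with bit $\beta$.
\item $u=m^{-1}c_{m,\beta}\,m$ and $u=m^{-1}y_m\,m\,y^{-1}$, with $p=c_\beta$, for each bit $\beta$ and each move $m$ such that $m^{-1}$ is applicable at type $\tau$.
\item $u=c_\beta$ and $u=yE(y_{m_0},y_{m_1})^{-1}$, with $p=c_{m_0,\beta_0}c_{m_1,\beta_1}$, if $\tau$ is non-terminal with moves $m_0,m_1$. Here $(\beta_0,\beta_1)$ is any pair of bits, and $\beta,E$ are assigned to it.
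\item $u=sy$, with $p=c_1$, if $\ind\tau\leq1$.
\end{enumerate}
One more family does not depend on a type:
\begin{enumerate}[label=(R\arabic*),start=7]
\item $u=xsx^{-1}$ and $u=xtx^{-1}$, for $x\in A_1$.
\end{enumerate}

Number all the relations $j=0,\dots,N-1$. Choose an integer $M>100N$ exceeding the length of every head. If the $j$-th relation is in one of the families (R1)--(R6) and belongs to the type $\tau$, its right-hand side is
\[ W=\prod_{i=100j+1}^{100j+100}a_\tau^{\,i}\,b_\tau^{\,M-i}\,p. \]
Let $D$ be the maximal length of the relators $Wu^{-1}$ defined so far, and set
\[ \lambda=D^{(k+2)C+3},\qquad \mu=100\lambda. \]
Note that $\lambda>M$. If the $j$-th relation is in (R7), its right-hand side is
\[ W=\prod_{i=100j+1}^{100j+100}s^{\,i}\,t^{\,\lambda-i}. \]
We call the factors of these products \emph{blocks}. Each block of $W$ contains every letter that occurs in $W$.

\begin{step}\label{step:G}
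The presentation of $G$ satisfies $C'(1/12)$ and no relator is a proper power.
\end{step}

\begin{proof}
Each head is reduced, and it neither begins nor ends with a letter of the corresponding $W$ or its inverse. Hence the words $Wu^{-1}$ are cyclically reduced. Among these cyclic words and their inverses, the subwords $a_\tau b_\tau$ and $st$ occur only inside blocks. A block together with the letter preceding it determines the exponent $i$, and each exponent is used once. Such a subword therefore has a single occurrence. In particular no relator is a proper power, and no piece contains a block with its preceding letter.

Consider a relator from (R1)--(R6). Its blocks have length at most $M+2$, so every subword of $W$ of length $3M$ contains a block with its preceding letter. A piece meets $W^{\pm1}$ in at most two subwords, and $|u|<M$. Thus a piece has length less than $7M$, while the relator has length at least $100M$. The same estimate holds for (R7) with $\lambda$ in place of $M$.
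\end{proof}

\subsection{The subgroup}

Say that a relation $u=W$ is \emph{active} at a vertex $v$ if every letter of $W$ labels a loop at $v$. For (R1)--(R6) this means that $v$ has type $\tau$ and that the letters of $p$ label loops at $v$. For (R7) it means that $v$ is an input.

If a relation is active at $v$, then its head labels a closed path at $v$. For (R1), (R3), (R6) and (R7) this is immediate from the definition of $\Gamma$. For (R2) it holds because $x$ and $x'$ act on different stacks. In (R4) the vertex $v$ has a value with bit $\beta$, so there are loops $c_{m,\beta}$ and $y_m$ at $vm^{-1}$ and a loop $y$ at $v$. In (R5) the vertices $vm_0$ and $vm_1$ have values with bits $\beta_0$ and $\beta_1$, so $v$ has a value with bit $\beta$ and carries the loops $c_\beta,y,y_{m_0},y_{m_1}$.

Let $Y$ be the $2$-complex obtained from $\Gamma$ by attaching, for each vertex $v$ and each relation active at $v$, a $2$-cell along the closed path at $v$ labelled $Wu^{-1}$.

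\begin{step}\label{step:inject}
Reading labels defines an injective homomorphism $\pi_1(Y,o)\to G$.
\end{step}

\begin{proof}
Consider a path labelled by more than half of a cyclic permutation of $(Wu^{-1})^{\pm1}$. The word $W$ has $100$ blocks of equal length, each longer than $u$, so the label contains a block or its inverse. All letters of the block label loops. The corresponding subpath therefore stays at one vertex $v$, and the relation is active at $v$. Since $\Gamma$ is folded, the whole path follows the boundary of the $2$-cell attached at $v$. Lemma~\ref{lem:inject} applies.
\end{proof}

For $x\in A_1$, let $\varphi_x$ be the substitution on positive words in $s,t$ that sends $s$ and $t$ to the right-hand sides of the relations with heads $xsx^{-1}$ and $xtx^{-1}$. For an input $w=x_1\cdots x_n$, put $\varphi_w=\varphi_{x_1}\circ\dots\circ\varphi_{x_n}$. It multiplies lengths by $\mu^n$.

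\begin{step}\label{step:presentation}
There are reduced words $J_w$, $w\in\bar L$, in the generators $S\sqcup\{a,b\}$ such that
\[ \pi_1(Y,o)=\langle S,a,b,s,t\mid\varphi_w(s)J_w,\ w\in\bar L\rangle. \]
For $v\in L$, deleting $a^{\pm1}$ and $b^{\pm1}$ from $J_{\bar v}$ leaves $r(v)$.
\end{step}

\begin{proof}
Call the edge from $v$ to $vx$ a \emph{tree edge} if $\ind x\geq\ind v$. Each vertex other than $o$ has exactly one incoming tree edge, labelled by the last letter of its last non-empty stack. Hence the tree edges form a spanning tree of $\Gamma$. Call the loops at $o$ with labels in $S\sqcup\{a,b,s,t\}$ the \emph{root loops}.

To each $2$-cell attached at a vertex $v$, except those from (R6), we assign an edge that occurs exactly once on its boundary:
\begin{itemize}
\item for (R1) and (R7), the loop at $vx$;
\item for (R2), the edge labelled $x'$ starting at $vx$;
\item for (R3) and (R5), the loop $c_\beta$ or $y$ at $v$ with which the head begins;
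\item for (R4), the loop $c_{m,\beta}$ or $y_m$ at $vm^{-1}$.
\end{itemize}
This is a bijection onto the set of edges that are neither tree edges nor root loops. Indeed, in the first two cases the initial vertex $vx$ of the edge determines $v$ and $x$ through its incoming tree edge. In the last two cases the cell is determined by the types and the bits of the vertices involved.

Order these edges as follows. First come those with labels in $A$, in $S$, or among $a_\tau,b_\tau,s,t$, ordered by the length $|v|$ of their initial vertex $v$. Then come the remaining loops, ordered by rank, where the loops $c_\beta,y$ at $v$ have rank $2\depth v$ and the loops $c_{m,\beta},y_m$ at $v$ have rank $2\depth(vm)+1$. This partial order is well-founded. On the boundary of the cell assigned to an edge $e$, every other edge is a tree edge, a root loop, or an edge preceding $e$. For (R2), note that both edges labelled $x$ are tree edges, since $\ind(vx')\leq\ind x$.

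We can now define a word $\omega(e)$ in the generators $S\sqcup\{a,b,s,t\}$ for every edge $e$. It is empty for a tree edge and is the label for a root loop. For any other edge, solve the boundary relation of its cell for $e$ and substitute the words already defined, without cancellation. These substitutions eliminate each such edge together with its cell. Hence $\pi_1(Y,o)$ is generated by the root loops, with one defining relator for each cell from (R6). By Lemma~\ref{lem:machine} there is exactly one such cell at each $w\in\bar L$, and there are no others.

Induction along the order gives the following facts.
\begin{itemize}
\item If $e$ is labelled by a letter of $A$ or by $a_\tau$, $b_\tau$, $c_\beta$ or $c_{m,\beta}$, then $\omega(e)$ involves only $a$ and $b$.
\item The loops $s,t$ at an input $w$ have words $\varphi_w(s),\varphi_w(t)$. No other word $\omega(e)$ involves $s$ or $t$.
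\item If $e$ is labelled by $\sigma\in S$, then the letters of $S^{\pm1}$ in $\omega(e)$ spell $\sigma$.
\item If $e$ is the loop $y$ or $y_m$ at $v$, then the letters of $S^{\pm1}$ in $\omega(e)$ spell the output word of $v$ or of $vm$ respectively.
\end{itemize}
The cell from (R6) at $w=\bar v$ has boundary label $syW^{-1}$. Let $J_w$ be the free reduction of the word obtained by applying $\omega$ to the part labelled $yW^{-1}$. Before reduction, its letters from $S^{\pm1}$ spell $r(v)$. Since $r(v)$ is reduced, none of them cancels.
\end{proof}

\subsection{Small cancellation in the subgroup}

We show that $J_w$ is much shorter than $\varphi_w(s)$, and that the words $\varphi_w(s)$ have small overlaps.

\begin{step}\label{step:length}
If $w\in\bar L$ has length $n$, then $|J_w|\leq\lambda^n\leq\mu^n/100$.
\end{step}

\begin{proof}
A word $\omega(e)$ defined by a cell from (R1)--(R5) is a product of fewer than $D$ earlier words and their inverses. By induction on $|v|$, if $e$ starts at $v$ and is labelled by a letter of $A\cup S$ or by $a_\tau$ or $b_\tau$, then $|\omega(e)|\leq D^{|v|}$.

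We claim that if $v$ has depth $h$ and $e$ is the loop $c_\beta$ or $y$ at $v$, then
\[ |\omega(e)|\leq D^{|v|+(k+2)h+1}. \]
For $h=0$ this follows from (R3). Let $h\geq1$ and let $m$ be one of the two moves assigned to the type of $v$. The vertices on the path from $v$ to $vm$ have length at most $|v|+k$, and $\depth(vm)\leq h-1$. By induction, the edges used to define the loops $c_{m,\beta}$ and $y_m$ at $v$ have words of length at most $D^{|v|+(k+2)h-1}$. The cells from (R4) and (R5) each contribute a further factor of at most $D$, and the claim follows.

Since $\depth w\leq Cn$ and $n\geq1$, we obtain $|J_w|\leq D^{n+(k+2)Cn+2}\leq\lambda^n$.
\end{proof}

Define $\theta_1=2\lambda$ and $\theta_n=\mu(\theta_{n-1}+2)$. Then
\begin{equation}\label{eq:theta}
\theta_n=2\lambda\mu^{n-1}+2(\mu+\dots+\mu^{n-1})\leq(2\lambda+4)\mu^{n-1}\leq\tfrac{3}{100}\mu^n.
\end{equation}

\begin{step}\label{step:overlap}
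Let $w,w'$ be inputs with $|w|=n\geq1$. Suppose that a word $U$ with $|U|\geq\theta_n$ occurs at position $l$ of $\varphi_w(ss)$ and at position $l'$ of $\varphi_{w'}(ss)$. Then $w$ is a prefix of $w'$ and $l\equiv l'\pmod{\mu^n}$.
\end{step}

\begin{proof}
As $|U|>2$, the word $w'$ is not empty. Write $w=xw_1$ and $w'=x'w_1'$ with $x,x'\in A_1$. Both $\varphi_w(ss)$ and $\varphi_{w'}(ss)$ are products of blocks $s^it^{\lambda-i}$, and the subword $ts$ occurs in them only between consecutive blocks. Since $|U|\geq2\lambda$, the first occurrence of $U$ contains a block with its preceding letter. The second occurrence therefore contains the same block in the same place. The exponent $i$ determines the relation from (R7) to which the block belongs and its position in that relation. Hence $x=x'$ and $l\equiv l'\pmod\mu$. This proves the case $n=1$.

Let $n\geq2$. The two occurrences of $U$ are cut in the same way into the words $\varphi_x(s)\neq\varphi_x(t)$, and they contain at least $|U|/\mu-2\geq\theta_{n-1}$ complete ones. These give a common subword of $\varphi_{w_1}(ss)$ and $\varphi_{w_1'}(ss)$ of length at least $\theta_{n-1}$, at positions whose difference is $(l-l')/\mu$. The statement follows by induction.
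\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:construction}]
For $v\in L$ let $\rho_v=\varphi_{\bar v}(s)J_{\bar v}$. This word is cyclically reduced, because its first factor is positive and the two factors involve disjoint sets of generators. Properties (1) and (2) follow from Steps~\ref{step:presentation} and~\ref{step:length}, and property (4) from Steps~\ref{step:G}, \ref{step:inject} and~\ref{step:presentation}.

To prove (3), let $n=|\bar v|$ and let $U$ be a subword of $\varphi_{\bar v}(s)$ of length at least $\theta_n$. It does not occur in any cyclic word $\rho_{v'}^{-1}$, where $s$ and $t$ have negative exponents. An occurrence of $U$ in a cyclic word $\rho_{v'}$ gives an occurrence in $\varphi_{\overline{v'}}(ss)$; the second $s$ covers the possibility that $J_{\overline{v'}}$ is empty. No word of $\bar L$ is a prefix of another, so Step~\ref{step:overlap} shows that $v'=v$ and that this occurrence is the original one.

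Thus the words $\rho_v$ represent distinct relators, and no piece contains $U^{\pm1}$. A piece of $\rho_v$ meets $\varphi_{\bar v}(s)$ in at most two subwords. By~\eqref{eq:theta} and Step~\ref{step:length}, its length is at most
\[ 2\theta_n+|J_{\bar v}|\leq\tfrac{7}{100}\mu^n<\tfrac1{12}|\rho_v|.\qedhere \]
\end{proof}

\section{Proof of Theorem~\ref{thm:restrictions}}\label{sec:restrictions}

In this section $H=\langle S\mid R\rangle$ satisfies $C'(1/6)$ and is a subgroup of an arbitrary hyperbolic group $G$. Fix a finite generating set $X\supseteq S$ of $G$. For a word $w$ over $X^{\pm1}$, let $|w|_G$ be the length of the element of $G$ that it represents.

The argument combines two known ideas. Loops in a hyperbolic group can be subdivided by chords of logarithmic length, compare~\cite{Gi02}, and balanced subdivisions lead to algorithms using little space, as in Savitch's theorem~\cite{Sa70}. For related bounds on the word problem of $G$, see~\cite{Lo05}.

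\subsection{Cutting loops}

\begin{lemma}\label{lem:cut}
There is a constant $K$ with the following property. Let $w$ be a word of length at most $N$ that is trivial in $G$, and suppose that $m\geq2$ of its letters are marked. Then some cyclic permutation of $w$ can be written as $w_1w_2w_3$, where each $w_i$, possibly empty, has at most $m/2$ marked letters and satisfies $|w_i|_G\leq K\log N$.
\end{lemma}

\begin{proof}
Let $z_0,z_1,\dots,z_n=z_0$ be the vertices of a loop labelled $w$ in the Cayley graph, and put $f(i)=d(z_0,z_i)$. Let $h\geq 0$ be the largest integer such that $f\geq h$ on some interval $I\subseteq[0,n]$ containing more than $m/2$ marked edges. Take $I$ maximal with this property, so that $f=h$ at both its endpoints. Let $Z_0=\{i\in I\colon f(i)=h\}$.

Choose $\delta$ such that Gromov products at $z_0$ satisfy $(z|z'')\geq\min\{(z|z'),(z'|z'')\}-\delta$. For consecutive points of $I$ we have $(z_i|z_{i+1})\geq h-\frac12$. By repeated halving, $(z_i|z_j)\geq h-\frac12-\delta\lceil\log N\rceil$ for all $i,j\in I$. Consequently
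\[ d(z_i,z_j)=2h-2(z_i|z_j)\leq1+2\delta\lceil\log N\rceil\qquad\text{for }i,j\in Z_0. \]

Let $Z$ consist of $Z_0$ and its neighbours in $I$. The corresponding vertices are pairwise at distance at most $3+2\delta\lceil\log N\rceil$. The points of $Z$ cut the loop into arcs. Each arc is the complement of $I$, a single edge, or an interval on which $f\geq h+1$. In every case it has at most $m/2$ marked edges. Pass to a minimal subset of $Z$ that still has this property. Any two consecutive arcs then have more than $m/2$ marked edges together, so there are at most three arcs.
\end{proof}

A \emph{pattern} is a word over $X^{\pm1}\sqcup\{*\}$. It is \emph{solvable} if each $*$ can be replaced by a letter of $S^{\pm1}$ so that the resulting word is trivial in $G$.

\begin{lemma}\label{lem:pattern}
Solvability of a pattern of length $n$ can be decided in space $O((\log n)^3)$.
\end{lemma}

\begin{proof}
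Let $\kappa=K\log(2n)$. We may assume that $n$ is large enough that $\kappa\log n\leq n$. Mark all letters of the given pattern, and apply the following recursive procedure.

If the current pattern $P$ has at most one marked letter, try all its substitutions using Dehn's algorithm for $G$. Otherwise, go through all decompositions $P_1P_2P_3$ of cyclic permutations of $P$ in which each factor has at most half of the marked letters, and through all unmarked words $g_1,g_2,g_3$ over $X^{\pm1}$ of length at most $\kappa$ with $g_1g_2g_3=1$ in $G$. Accept $P$ if, for some choice, all three patterns $P_ig_i^{-1}$ are accepted.

The recursion has depth at most $\log n$, so all patterns that occur have length at most $n+\kappa\log n\leq2n$. By induction, an accepted pattern is solvable. Conversely, applying Lemma~\ref{lem:cut} to a solution shows by induction that a solvable pattern is accepted.

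A pattern at depth $j$ is a concatenation of at most $2j+1$ parts, each of which is an interval of the input or an unmarked word. The unmarked words have total length at most $j\kappa$. Storing intervals by their endpoints, each level of the recursion uses space $O((\log n)^2)$. So does Dehn's algorithm, which is applied only to words of length $O((\log n)^2)$.
\end{proof}

\subsection{Listing the relators}

\begin{proof}[Proof of Theorem~\ref{thm:restrictions}]
We may ignore the finitely many relators of length one. Apply Lemma~\ref{lem:cut} to a relator of length $n\geq2$ with all letters marked, and split off the last letter of each non-empty factor. This gives a representative
\begin{equation}\label{eq:form}
u_1\sigma_1u_2\sigma_2u_3\sigma_3,\qquad |u_i|<n/2,\quad |u_i|_G\leq K\log n+1,
\end{equation}
where each $\sigma_i$ is empty or a letter of $S^{\pm1}$. By Lemma~\ref{lem:convex}, $u_i$ is the unique geodesic word of $H$ representing its element. Since $H\leq G$, the word $u_i$ is determined by its image in $G$. Balls of radius $K\log n+1$ in $G$ have size polynomial in $n$, which proves the first assertion.

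To list the relators of length $n$, go through all choices of words $g_1,g_2,g_3$ over $X^{\pm1}$ of length at most $K\log n+1$, of integers $0\leq n_1,n_2,n_3<n/2$, and of $\sigma_1,\sigma_2,\sigma_3$, subject to $\sum_i(n_i+|\sigma_i|)=n$. A choice is stored in space $O(\log n)$. Define $u_i$ to be the word of length $n_i$ whose $j$-th letter is the first $\sigma\in S^{\pm1}$ for which the pattern
\[ *^{\,j-1}\,\sigma\,*^{\,n_i-j}\,g_i^{-1} \]
is solvable. Discard the choice if some letter is undefined. By the uniqueness above, every relator of length $n$ has a representative~\eqref{eq:form} among the candidates $w=u_1\sigma_1u_2\sigma_2u_3\sigma_3$ obtained in this way.

Print a candidate $w$ if it satisfies the conditions of Lemma~\ref{lem:recognize}. These can be tested with Lemma~\ref{lem:pattern}: the word $w$ is trivial in $H$ exactly when it is a solvable pattern, and a cyclic subword $u$ is geodesic in $H$ exactly when none of the patterns $u\,*^{\,j}$ with $0\leq j<|u|$ is solvable. The candidate is never stored. Each of its letters is recomputed when needed, again by Lemma~\ref{lem:pattern}. All patterns involved have length $O(n)$ and the calls are nested to depth two, so the total space is $O((\log n)^3)$.
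\end{proof}

\end{document}
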